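\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}
\title[Critical points of spherical harmonics]{Critical Points of Spherical Harmonics via Angular Maps and Common Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
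\begin{document}
\begin{abstract}
Let $u$ be a real spherical harmonic of degree $n\ge2$ on the round two-sphere. We prove that either $u$ is zonal, or $u$ has finitely many critical points and at least $2n$ of them are strict local extrema. The least possible number of critical points is exactly $2n+2$, and it is $4n-2$ among Morse harmonics. On $S^m$ with $m\ge3$, in contrast, we construct in every degree $n\ge5$ a Morse harmonic with $4m-6$ critical points if $n$ is odd, and $2m+10$ if $n$ is even. This answers Yau's question on the growth of the number of critical points for all round spheres. We also prove Gichev's conjecture that two spherical harmonics of degree $n$ on $S^2$ have at least $2n$ common zeros, counted with multiplicity. The lower bounds come from one principle: a polynomial map with a small angular class takes its values in a polynomially varying half-plane, and a map made of eigenfunctions with one eigenvalue cannot do so.
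\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $S^m\subset\R^{m+1}$ be the unit sphere with its round metric, and let $\HH_n(\R^{m+1})$ be the space of real homogeneous harmonic polynomials of degree $n$. Restriction to $S^m$ identifies this space with the eigenspace of $-\Delta_{S^m}$ for the eigenvalue $n(n+m-1)$. By a critical point of $u\in\HH_n(\R^{m+1})$ we always mean a critical point of $u|_{S^m}$, and we call $u$ \emph{Morse} if all its critical points are nondegenerate. A harmonic on $S^2$ is \emph{zonal} if it is invariant under the rotations about some axis, and \emph{sectoral} if it is a rotation of a nonzero multiple of $\re(x_1+ix_2)^n$.

Yau \cite[Problem~76]{Yau1982} asked whether the number of critical points of a Laplace eigenfunction grows with the eigenvalue. The problem of estimating this number for spherical harmonics on $S^2$ was posed in \cite{Arnold1989}; see also \cite{Gichev2009}. Our first result gives the exact minimum in every degree.

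\begin{mainthm}\label{crit-main}
Let $n\ge2$, and let $u\in\HH_n(\R^3)$ be nonzero and not zonal. Then $u$ has finitely many critical points on $S^2$, and the following hold.
\begin{enumerate}
\item[(a)] At least $2n$ critical points are strict local extrema.
\item[(b)] There are at least $2n+2$ critical points. For $n\ge3$, equality holds exactly when $u$ is sectoral.
\item[(c)] If $u$ is Morse, there are at least $4n-2$ critical points.
\end{enumerate}
Each bound is attained for every $n\ge2$.
\end{mainthm}

In higher dimensions the number of critical points need not grow at all.

\begin{mainthm}\label{crit-high}
Let $m\ge3$ and $n\ge5$. There is a Morse harmonic in $\HH_n(\R^{m+1})$ with exactly $4m-6$ critical points if $n$ is odd, and one with exactly $2m+10$ critical points if $n$ is even.
\end{mainthm}

A nonzero zonal harmonic of degree $n\ge2$ on $S^2$ has $n-1$ circles of critical points, and a nonzero harmonic of degree $n$ on $S^1$ has $2n$ critical points. The two theorems therefore decide Yau's question for every round sphere.

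\begin{maincor}\label{crit-dichotomy}
The least number of critical points of a nonzero spherical harmonic of degree $n$ on $S^m$ tends to infinity with $n$ if $m\le2$, and is bounded in $n$ if $m\ge3$.
\end{maincor}

Jakobson and Nadirashvili \cite{JN1999} answered Yau's question negatively for a specially constructed metric on the two-torus. In the opposite direction, Buhovsky, Logunov, and Sodin \cite{BLS} found a metric on the torus whose eigenfunctions can have infinitely many isolated critical points. On round spheres, the largest number of critical points of a Morse harmonic is known, by the work of Cartwright and Sturmfels \cite{CS2013}, Gichev \cite{Gichev2009}, and Kozhasov \cite{Kozhasov}. On $S^2$ it equals $2(n^2-n+1)$. Maccioni \cite{Maccioni} bounded the number of critical points of a ternary form from below in terms of the number of its ovals. That bound does not force growth with $n$, because Lewy \cite{Lewy1977} constructed harmonics of every degree with at most three nodal domains.

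General closed surfaces are the subject of a very recent preprint of Gu and Yau \cite{GuYau}. We have not been able to examine its full text, and so we claim no priority for the purely qualitative statement that the number of critical points on $S^2$ tends to infinity. The content of Theorem~\ref{crit-main} is the exact minimum.

The critical points of $u$ are the common zeros of its derivatives along the rotation fields, and these derivatives are harmonics of the same degree. This leads to a second problem. Gichev \cite{Gichev2004} proved that two eigenfunctions with the same positive eigenvalue have a common zero on any closed manifold with vanishing first de Rham cohomology. In \cite[Section~2]{Gichev2009} he conjectured, on the basis of computer experiments, that two harmonics of degree $n$ on $S^2$ have at least $2n$ common zeros, where a point at which they vanish to orders $k$ and $l$ is counted $kl$ times. He proved this when one of the two is zonal. We prove a stronger statement. Here $d_p(u,v)$ denotes the winding number of $u+iv$ around $p$.

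\begin{mainthm}\label{crit-common}
Let $n\ge2$, and suppose that the set $Z$ of common zeros of $u,v\in\HH_n(\R^3)$ on $S^2$ is finite. Then
\[
 \sum_{p\in Z}\min(\ord_pu,\ord_pv)\ \ge\ \sum_{p\in Z}|d_p(u,v)|\ \ge\ 2n .
\]
In particular, Gichev's conjecture holds, and nodal sets that cross transversally meet in at least $2n$ points. The bound is attained for every $n$.
\end{mainthm}

Our method resembles the proof by Luan and Tam \cite{LuanTam} of the planar convexity of isotropy orbits. They attach to a planar map and an omitted point the cohomology class of the angular map. They show that a vanishing class confines the image to a half-plane, and they control the class through common zeros of eigenfunctions supplied by a group action. Both steps have quantitative analogues here. The vanishing of the class is replaced by a bound on its $\ell^1$-norm, and the half-plane is allowed to vary polynomially. The two-piece property used in \cite{LuanTam} fails in high degree, and its role is taken by the signature formula of Eisenbud--Levine and Khimshiashvili.

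Section~\ref{sec:angular} contains the half-plane statement. In Section~\ref{sec:zero} we apply it to harmonics and show that only zonal harmonics have curves of critical points. Theorems~\ref{crit-main} and~\ref{crit-common} are proved in Section~\ref{sec:two}, and Theorem~\ref{crit-high} in Section~\ref{sec:high}. Section~\ref{sec:extensions} extends Theorem~\ref{crit-common} to orthogonal polynomials in two variables and discusses related work.

\section{Half-plane certificates and angular maps}\label{sec:angular}

Let $F$ be a continuous map from an oriented surface to $\R^2$ with finite zero set $Z$. Its \emph{angular map} is $\theta_F=F/|F|$, and $d_p(F)$ is the degree of $\theta_F$ on a small positively oriented circle around $p\in Z$. On $S^2$ these integers determine the class $[\theta_F]\in H^1(S^2\setminus Z;\Z)$, and we put
\[
 \|\theta_F\|=\sum_{p\in Z}|d_p(F)|.
\]
For a tangent vector field $F$ on $S^2$ with finitely many zeros we use the same notation, with the Poincar\'e--Hopf index $\ind_pF$ in place of $d_p(F)$.

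We use the following theorem of Eisenbud and Levine \cite{EL1977} and Khimshiashvili \cite{Khim1977}. Let $f=(f_1,f_2)$ be a real polynomial map of the plane with $f(p)=0$, and suppose that the local algebra $A_p$ of $f$ at $p$ is finite-dimensional. Then the class $J_p\in A_p$ of the Jacobian determinant is nonzero. Moreover, for every linear functional $\varphi$ on $A_p$ with $\varphi(J_p)>0$, the form $(a,b)\mapsto\varphi(ab)$ is nondegenerate and has signature $d_p(f)$.

\begin{lemma}\label{crit-inertia}
Suppose that $A=\R[y_1,y_2]/(f_1,f_2)$ has finite dimension $\ell$. Put $\nu=\sum_p|d_p(f)|$, the sum being over the real zeros of $f=(f_1,f_2)$. Let $\varphi$ be a linear functional on $A$, and let $W\subset A$ be a subspace such that $\varphi(a^2)>0$ for all nonzero $a\in W$. Then
\[
 2\dim W\le\ell+\nu .
\]
\end{lemma}
\begin{proof}
The algebra $A$ is a product of local algebras. Those with residue field $\R$ are the algebras $A_p$ of the real zeros, and the others have residue field $\C$. The hypothesis on $\varphi$ is an open condition, so we may assume that $\varphi(J_p)\ne0$ for every real zero $p$. The local factors are mutually orthogonal for the form $B(a,b)=\varphi(ab)$.

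On $A_p$ the form $B$ is nondegenerate with signature $\pm d_p(f)$. Its positive index there is thus at most $\frac12(\dim A_p+|d_p(f)|)$. A factor with residue field $\C$ contains an element $j$ with $j^2=-1$, by Hensel's lemma. Since $B(ja,ja)=-B(a,a)$, the positive and negative indices of $B$ on this factor are equal, so each is at most half its real dimension. Adding these bounds, we find that the positive index of $B$ is at most $\frac12(\ell+\nu)$.
\end{proof}

Write $R=\R[x_1,x_2,x_3]$, and let $R_k$ be the space of forms of degree $k$. For $u\in R_n$, the map $x\times\nabla u$ has components in $R_n$. On $S^2$ it is the spherical gradient of $u$ turned through a right angle. Its zeros are therefore the critical points of $u$, and its indices are those of the spherical gradient.

\begin{proposition}\label{crit-halfplane}
Let $n\ge2$, and let $F=(F_1,\dots,F_s)$ have components in $R_n$ with no nonconstant common factor. Assume one of the following:
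\begin{enumerate}
\item[(a)] $s=2$ and $\|\theta_F\|<2n$;
\item[(b)] $F=x\times\nabla u$ for some $u\in R_n$, and $\|\theta_F\|<4n-2$.
\end{enumerate}
Then there are $h_1,\dots,h_s\in R_{n-2}$ such that $\sum_ih_iF_i$ is a nonzero sum of squares of forms.
\end{proposition}
\begin{proof}
Let $I=(F_1,\dots,F_s)$. Since the $F_i$ have no common factor, $I$ has finitely many zeros in $\PP^2(\C)$. After a rotation we may assume that $x_3$ vanishes at none of them. Put $f_i(y)=F_i(y_1,y_2,1)$. In case (b), the relation $\sum_ix_iF_i=0$ gives $f_3=-y_1f_1-y_2f_2$. So in both cases the dehomogenization of $I$ is $(f_1,f_2)$. Let $A$, $\ell$, and $\nu$ be as in Lemma~\ref{crit-inertia}.

\emph{Step 1: $\|\theta_F\|=2\nu$.} Central projection identifies the open upper hemisphere with the $y$-plane, and there $(F_1,F_2)=x_3^n(f_1,f_2)$. In case (b), forgetting the third coordinate trivializes the tangent bundle of this hemisphere and turns the field $F$ into $(F_1,F_2)$. In both cases the upper hemisphere thus contributes $\nu$ to $\|\theta_F\|$. By antipodal symmetry the lower hemisphere contributes the same amount, and the equator contains no zero.

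\emph{Step 2: $x_3$ is not a zero divisor on $R/I$, and $\ell+\nu<n(n+1)$.} In case (a), the forms $F_1,F_2,x_3$ have no common zero in $\C^3\setminus\{0\}$, so they are a regular sequence. B\'ezout's theorem gives $\ell=n^2$, and Step~1 gives $\nu<n$.

In case (b), $I$ is generated by the maximal minors of the $3\times2$ matrix with columns $x$ and $\nabla u$, and it has codimension two. By the Hilbert--Burch theorem \cite[Theorem~20.15]{Eisenbud}, the sequence
\[
 0\longrightarrow R(-n-1)\oplus R(-2n+1)\longrightarrow R(-n)^3
 \longrightarrow R\longrightarrow R/I\longrightarrow0
\]
is exact. Hence $R/I$ is Cohen--Macaulay of dimension one. Its associated primes are minimal and do not contain $x_3$, so $x_3$ is not a zero divisor. The resolution also gives the Hilbert polynomial of $R/I$, which is the constant
\[
 \ell=\tfrac12\bigl((n+1)^2+(2n-1)^2-3n^2\bigr)=n^2-n+1 .
\]
Step~1 gives $\nu<2n-1$, so again $\ell+\nu<n(n+1)$.

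\emph{Step 3: separation.} If a form $G$ dehomogenizes to an element of $(f_1,f_2)$, then $x_3^NG\in I$ for some $N$, and so $G\in I$ by Step~2. Hence the kernel of the dehomogenization map $R_{2n-2}\to A$ is
\[
 I_{2n-2}=\Bigl\{\sum_ih_iF_i:h_i\in R_{n-2}\Bigr\}.
\]
Fix a norm on $R_{n-1}$ and put $K=\conv\{g^2:g\in R_{n-1},\ \|g\|=1\}$. This is a compact convex set of nonzero sums of squares. If the conclusion fails, then $K\cap I_{2n-2}=\emptyset$, so the image of $K$ in $A$ does not contain $0$. Some linear functional $\varphi$ on $A$ is then positive on this image. It follows that $R_{n-1}$ maps injectively onto a subspace $W\subset A$ with $\varphi(a^2)>0$ for all nonzero $a\in W$. Lemma~\ref{crit-inertia} gives $n(n+1)=2\dim W\le\ell+\nu$, which contradicts Step~2.
\end{proof}

In case (a), the conclusion says that $F(x)$ lies in the half-plane $\{y:\langle h(x),y\rangle\ge0\}$ wherever $h=(h_1,h_2)$ is nonzero.

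\section{The common-zero method and the rotation fields}\label{sec:zero}

Eigenfunctions with different eigenvalues are orthogonal. Therefore
\begin{equation}\label{crit-orth}
 \int_{S^2}uh=0\qquad\text{for }u\in\HH_n(\R^3)\text{ and every polynomial $h$ with }\deg h<n .
\end{equation}
The Laplacian commutes with rotations, so the components of $x\times\nabla u$ belong to $\HH_n(\R^3)$ whenever $u$ does.

\begin{proposition}\label{crit-norm}
Let $n\ge2$ and $u,v\in\HH_n(\R^3)$.
\begin{enumerate}
\item[(a)] If $F=(u,v)$ has finitely many zeros on $S^2$, then $\|\theta_F\|\ge2n$.
\item[(b)] If $F=x\times\nabla u$ has finitely many zeros on $S^2$, then $\|\theta_F\|\ge4n-2$.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases the components $F_i$ lie in $\HH_n(\R^3)$ and are not all zero. Suppose that they have a nonconstant common factor $g$, which we may take to be real, and write $F_i=gq_i$. Then $g$ has finitely many zeros on $S^2$. The complement of a finite set in $S^2$ is connected, so $g$ does not change sign. By \eqref{crit-orth},
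\[
 \int_{S^2}gq_i^2=\int_{S^2}F_iq_i=0 .
\]
Thus every $q_i$ is zero, a contradiction. So there is no common factor.

If the stated bound failed, Proposition~\ref{crit-halfplane} would give $h_i\in R_{n-2}$ such that $\sum_ih_iF_i$ has positive integral over $S^2$. By \eqref{crit-orth}, this integral is zero.
\end{proof}

To turn these bounds into counts of points, we need the local structure of an eigenfunction. For an isolated critical point $p$ of $u$, we write $\ind_p$ for the Poincar\'e--Hopf index of the spherical gradient.

\begin{lemma}\label{crit-local}
Let $n\ge1$, let $u\in\HH_n(\R^3)$ be nonzero, and let $p\in S^2$.
\begin{enumerate}
\item[(a)] If $u$ vanishes at $p$ to order $k\ge1$, then $u$ has exactly $2k$ zeros on each small circle around $p$. If $k\ge2$, then $p$ is an isolated critical point and $\ind_p=1-k$.
\item[(b)] If $p$ is an isolated critical point and $u(p)\ne0$, then $\ind_p\in\{-1,0,1\}$.
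\item[(c)] An isolated critical point has $\ind_p\le1$, with equality exactly when it is a strict local extremum.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), the eigenvalue equation shows that the leading Taylor term of $u$ in normal coordinates $\zeta\in\C$ is harmonic. So $u=\re(c\zeta^k)+O(|\zeta|^{k+1})$ with $c\ne0$, and the expansion may be differentiated. This gives (a), and shows that $p$ is not a local extremum.

In case (b), the Hessian at $p$ has trace $-n(n+1)u(p)\ne0$. By the splitting lemma and analyticity, there are local coordinates in which $u=u(p)\pm s^2\pm t^j$ with $j\ge2$. The index is $0$ if $j$ is odd. If $j$ is even, the index is $1$ when the two signs agree and $-1$ otherwise. This proves (b) and (c).
\end{proof}

\begin{proposition}\label{crit-zonal}
Let $n\ge1$. If a nonzero $u\in\HH_n(\R^3)$ has infinitely many critical points on $S^2$, then $u$ is zonal.
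\end{proposition}
\begin{proof}
We work on the complex sphere $\Sigma=\{x\in\C^3:x_1^2+x_2^2+x_3^2=1\}$. The classical parametrization
\[
 x=\frac1{z-w}\bigl(1-zw,\ i(1+zw),\ z+w\bigr)
\]
identifies $\Sigma$ with the complement of the diagonal in $\PP^1\times\PP^1$. Applying one M\"obius transformation to both $z$ and $w$ corresponds to an element of $\mathrm{SO}(3,\C)$, and exchanging $z$ and $w$ corresponds to $x\mapsto-x$. Both operations preserve $\HH_n(\R^3)\otimes\C$, and we use them freely. The eigenvalue equation becomes
\begin{equation}\label{crit-pde}
 (z-w)^2u_{zw}=-n(n+1)u .
\end{equation}
For every $\tau\in\C$, the function $(1+\tau z)(1+\tau w)/(z-w)$ is an isotropic linear form in $x$, so its $n$th power is harmonic. Expanding in $\tau$, we obtain a basis of $\HH_n(\R^3)\otimes\C$:
\begin{equation}\label{crit-basis}
 \frac{B_r(z,w)}{(z-w)^n},\qquad
 B_r(z,w)=\sum_j\binom n{r-j}\binom nj z^{r-j}w^j\qquad(0\le r\le2n).
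\end{equation}

\emph{Step 1: the critical curve.} The algebraic set $\{du=0\}\subsetneq\Sigma$ has an irreducible component $C$ which is a curve containing infinitely many real points. These accumulate at a real point of $C$, where $u\ne0$ by Lemma~\ref{crit-local}(a). Thus $u$ equals a nonzero constant on $C$, and \eqref{crit-pde} gives $u_{zw}\ne0$ along $C$. Near each of its points, $C$ therefore coincides with the smooth curve $\{u_z=0\}$, on which $z$ is a local coordinate. In the same way, $w$ is a local coordinate on $C$.

Let $X$ be the smooth compactification of $C$. Let $g$ be its genus and let $\sigma\ge1$ be the number of points of $X\setminus C$. The functions $z,w$ extend to maps $X\to\PP^1$ that are unramified on $C$ and agree on $X\setminus C$. The M\"obius-invariant quadratic differential
\[
 \omega=\frac{dz\,dw}{(z-w)^2}
\]
is meromorphic on $X$ and has no zero or pole on $C$.

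\emph{Step 2: the points at infinity.} Fix a point of $X\setminus C$. We may assume that $z=w=0$ there and that $s=w/z$ has a finite limit $s_0$. We claim that $s_0\notin\{0,1\}$. Let $r$ be the least index occurring in the expansion of $u$ in the basis \eqref{crit-basis}, and put $b(s)=B_r(1,s)$. In the coordinates $(z,s)$,
\[
 u=z^{r-n}\,\frac{\gamma b(s)+zT(z,s)}{(1-s)^n},
\]
where $\gamma\ne0$ and $T$ is a polynomial. Along $C$ we have $\partial_su=0$ and $u\ne0$, so
\begin{equation}\label{crit-log}
 \frac{\gamma b'(s)+zT_s(z,s)}{\gamma b(s)+zT(z,s)}+\frac n{1-s}=0 .
\end{equation}
If $s_0=1$, the first term stays bounded, because $b(1)=\binom{2n}r\ne0$, while the second does not. If $s_0=0$, then $r\le n$, since otherwise $u$ would tend to zero along $C$. Hence $b(0)=\binom nr>0$ and $b'(0)\ge0$, and the left side of \eqref{crit-log} tends to $b'(0)/b(0)+n>0$. Both cases are impossible, which proves the claim.

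It follows that $z$, $w$, and $z-w$ vanish to the same order at our point. In particular, $\omega$ has a double pole there.

\emph{Step 3: $C$ is a rotation orbit.} The divisor of $\omega$ has degree $4g-4=-2\sigma$. Thus $g=0$ and $\sigma=2$, and we may identify $C$ with $\C^*$, with coordinate $t$. By Step~2, $z$ and $w$ have the same ramification indices $e_0$ and $e_\infty$ at the two ends. If $D$ is the degree of either map, the Riemann--Hurwitz formula gives $e_0+e_\infty=2D$, and so $e_0=e_\infty=D$. In particular $z(0)\ne z(\infty)$. After a M\"obius transformation, both $z$ and $w$ are nonzero multiples of $t^D$. Hence $C=\{w=sz,\ z\ne0,\infty\}$ for a constant $s\notin\{0,1\}$.

\emph{Step 4: $u$ is invariant.} The complex rotation field $\xi=z\partial_z+w\partial_w$ is tangent to $C$, and $du$ vanishes along $C$. So $v=\xi u$ and $dv$ vanish along $C$, and $v$ satisfies \eqref{crit-pde}. If $v\not\equiv0$, write $v=(w-sz)^kh$ near $C$, with $k\ge2$ and $h|_C\not\equiv0$. Then
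\[
 v_{zw}=-sk(k-1)(w-sz)^{k-2}h+O\bigl((w-sz)^{k-1}\bigr),
\]
which contradicts \eqref{crit-pde}. Thus $\xi u=0$.

In the original coordinates, this says that $\sum_ia_i(x\times\nabla u)_i=0$ for some nonzero $a\in\C^3$. Since $u$ is real, the same identity holds for the real and imaginary parts of $a$. One of them is nonzero, and $u$ is invariant under the rotations about it.
\end{proof}

\section{Critical points and common zeros on the two-sphere}\label{sec:two}

We begin with the extremal examples.

\begin{example}\label{crit-examples}
Let $n\ge2$. Use the height $t=x_3$ and the longitude $\phi$ as coordinates, and let $P_n$ be the Legendre polynomial.

(i) The sectoral harmonic $(1-t^2)^{n/2}\cos n\phi$ has $2n$ extrema on the equator. Its only other critical points are the two poles.

(ii) Consider the harmonic $x_1P_n'(x_3)=q(t)\cos\phi$, where $q=\sqrt{1-t^2}\,P_n'$. The function $q$ vanishes at $\pm1$ and has $n-1$ simple zeros in $(-1,1)$. The polynomial $\sqrt{1-t^2}\,q'$ has degree $n$, so by Rolle's theorem it has exactly one simple zero between any two consecutive zeros of $q$, and no other zero. We obtain $2n$ nondegenerate extrema where $\sin\phi=q'=0$, and $2n-2$ nondegenerate saddles where $\cos\phi=q=0$. The poles are not critical, because $P_n'(\pm1)\ne0$. This harmonic is thus Morse with $4n-2$ critical points.

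(iii) The harmonics $P_n(x_3)$ and $x_1P_n'(x_3)$ have exactly $2n$ common zeros, given by $x_1=P_n(x_3)=0$. Their nodal sets cross transversally at each of them.
\end{example}

\begin{proof}[Proof of Theorem~\ref{crit-main}]
The critical set is finite by Proposition~\ref{crit-zonal}. Let $E$ be the number of strict local extrema, and let $S$ be the sum of $|\ind_p|$ over the remaining critical points. By Lemma~\ref{crit-local}(c), the extrema have index $1$ and the remaining points have index at most $0$. The Poincar\'e--Hopf theorem and Proposition~\ref{crit-norm}(b) give
\[
 E-S=2,\qquad E+S\ge4n-2 .
\]
Hence $E\ge2n$, which is (a). If $u$ is Morse, the number of critical points is $E+S$, and (c) follows.

Since $S=E-2>0$, some critical point $p$ has negative index, and $-p$ has the same index. This gives the bound in (b). Suppose that equality holds and $n\ge3$. Then $E=2n$ and $\ind_p=1-n\le-2$. By Lemma~\ref{crit-local}, $u$ vanishes at $p$ to order $n$. Rotate $p$ to the north pole and write $u=\sum_{j=0}^nu_j(x_1,x_2)x_3^{n-j}$, with $u_j$ homogeneous of degree $j$. Then $u_j=0$ for $j<n$. So $u$ is a harmonic form in $x_1,x_2$, that is, $u$ is sectoral.

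Parts (i) and (ii) of Example~\ref{crit-examples} show that all the bounds are attained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit-common}]
The second inequality is Proposition~\ref{crit-norm}(a). For the first, note that $u$ and $v$ are nonzero, since the nodal set of a single harmonic is infinite. On a small circle around $p\in Z$, the angular map of $u+iv$ takes each of the values $i$ and $-i$ at least $|d_p(u,v)|$ times. So $u$ has at least $2|d_p(u,v)|$ zeros on that circle, and Lemma~\ref{crit-local}(a) gives $|d_p(u,v)|\le\ord_pu$. The same argument applies to $v$. Example~\ref{crit-examples}(iii) shows that the bound is attained.
\end{proof}

\section{Few critical points in higher dimensions}\label{sec:high}

We first construct the examples on $S^3$ and then raise the dimension one step at a time. Both parts require control of the gradient map as well as of the critical points.

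A form $V$ of degree $n\ge2$ on $\R^d$ is \emph{nonsingular} if $\nabla V\ne0$ on $\R^d\setminus\{0\}$. By Euler's identity, this means that $0$ is not a critical value of $V|_{S^{d-1}}$. We say that $V$ has property $(G_M)$ if it is nonsingular and, for some $a\ne0$, the equation $\nabla V(y)=a$ has exactly $M$ solutions, at each of which $V\ne0$ and the Hessian of $V$ is invertible.

Property $(G_M)$ is preserved by invertible linear substitutions and by multiplication by nonzero constants. It is also an open condition on $V$. Indeed, an estimate $|\nabla V(y)|\ge c|y|^{n-1}$ holds uniformly for all nearby forms, so the solutions stay in a compact set and the implicit function theorem applies.

We say that $u\in\HH_n(\R^d)$ has \emph{type $(N,M)$} if it has property $(G_M)$ and is Morse with exactly $N$ critical points.

We use the following standard fact. A connected compact submanifold $C$ of critical points of a function $f$ is \emph{nondegenerate} if the Hessian of $f$ is nondegenerate in the normal directions.

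\begin{lemma}\label{crit-bott}
Let $C$ be a nondegenerate critical submanifold of $f$, and let $h$ be a smooth function such that $h|_C$ is Morse. For all small $\varepsilon\ne0$, the function $f+\varepsilon h$ has exactly as many critical points in a fixed neighborhood of $C$ as $h|_C$ has, and they are nondegenerate.
\end{lemma}
\begin{proof}
By the implicit function theorem, $f+\varepsilon h$ has a unique critical point along each fiber of a small tubular neighborhood. Evaluating at that point gives a function on $C$ whose critical points correspond to those of $f+\varepsilon h$, with nondegeneracy preserved. This function equals $f(C)+\varepsilon h|_C+O(\varepsilon^2)$ in $C^2$.
\end{proof}

\subsection{The three-sphere}

In this subsection $(z,w)$ are the coordinates of $\C^2=\R^4$, and $n\ge5$. For $p\in\{0,1,2\}$ with $n-p=2l$ even, put
\[
 Y_p=\re(z^p)\,Q_p(|z|^2,|w|^2),\qquad
 Q_p(s,t)=\binom{l+p}{p}^{-1}\sum_{j=0}^l(-1)^j\binom lj\binom{l+p}{j+p}s^jt^{l-j}.
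\]
Then $Q_p(0,1)=1$. Moreover $Y_p\in\HH_n(\R^4)$, as one checks from
\[
 \Delta_z(z^p|z|^{2j})=4j(j+p)z^p|z|^{2j-2},\qquad
 \Delta_w|w|^{2k}=4k^2|w|^{2k-2}.
\]
We shall need that
\begin{equation}\label{crit-nonzero}
 Q_p(n-1,1)\ne0\qquad(p=1,2).
\end{equation}
To see this, observe that the integer $\binom{l+p}pQ_p(n-1,1)$ is congruent to $\binom{l+p}p$ modulo $n-1$, and that $l\ge2$. For $p=1$, the number $l+1$ is not divisible by $n-1=2l$. For $p=2$, we have $8\binom{l+2}2=(2l+2)(2l+4)\equiv3$ modulo $n-1=2l+1\ge5$.

For $\delta>0$ define $u_0=\re(z^{n-1}w)$ and
\[
 u_\delta=\begin{cases}u_0-\delta^{n-2}Y_1,& n\text{ odd},\\
 u_0+\delta^{n-1}Y_0,& n\text{ even}.\end{cases}
\]

\begin{lemma}\label{crit-gradient}
For small $\delta>0$, the harmonic $u_\delta$ has property $(G_2)$ if $n$ is odd and property $(G_1)$ if $n$ is even.
\end{lemma}
\begin{proof}
As $\delta\to0$, the forms $\delta^{1-n}u_\delta(\delta z,w)$ converge to
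\[
 V=\re(z^{n-1}w)+b(z)|w|^k,
\]
where $(b,k)=(-\re z,\,n-1)$ for odd $n$ and $(b,k)=(1,n)$ for even $n$. It suffices to prove the property for $V$, and we take $a=(1,0)$. Writing gradients as complex numbers, we have
\[
 \nabla_zV=(n-1)\bar z^{\,n-2}\bar w+|w|^k\nabla b,\qquad
 \nabla_wV=\bar z^{\,n-1}+kb(z)|w|^{k-2}w .
\]
At a point $(0,w)\ne0$, the gradient is $(-|w|^{n-1},0)$ for odd $n$ and $(0,n|w|^{n-2}w)$ for even $n$. It is neither $0$ nor $a$.

Now let $z=\rho e^{i\phi}\ne0$. The equation $\nabla_wV=0$ has a solution only if $b(z)\ne0$. In that case it has a unique solution $w(z)\ne0$, which is smooth and positively homogeneous of degree one, and the Hessian of $V$ in $w$ is invertible there. Multiplying the equation by $\bar w$ gives $\bar z^{\,n-1}\bar w=-kb(z)|w|^k$. Hence
\[
 \Phi(z):=\nabla_zV(z,w(z))=
 \begin{cases}|w(z)|^{n-1}\bigl((n-1)^2e^{i\phi}\cos\phi-1\bigr),& n\text{ odd},\ \cos\phi\ne0,\\[2pt]
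 -n(n-1)|w(z)|^n\rho^{-1}e^{i\phi},& n\text{ even}.\end{cases}
\]
This function has no zero, so $V$ is nonsingular. It is real and positive exactly on the rays $\phi=0,\pi$ for odd $n$, and on the ray $\phi=\pi$ for even $n$. On these rays $\partial_\phi\arg\Phi\ne0$. Since $\Phi$ is positively homogeneous of degree $n-1$, the equation $\Phi=1$ has one solution on each such ray, and $D\Phi$ is invertible there. The matrix $D\Phi$ is the Schur complement of the $w$-block in the Hessian of $V$, so that Hessian is invertible. Finally, Euler's identity gives $nV=\re z\ne0$ at each solution.
\end{proof}

\begin{proposition}\label{crit-base}
Let $n\ge5$. The space $\HH_n(\R^4)$ contains a harmonic of type $(6,2)$ if $n$ is odd, and one of type $(16,1)$ if $n$ is even.
\end{proposition}
\begin{proof}
On $S^3$ write $z=\rho e^{i\alpha}$ and $w=\sqrt{1-\rho^2}\,e^{i\beta}$, and put $\gamma=(n-1)\alpha+\beta$. Then $u_0=f(\rho)\cos\gamma$, where
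\[
 f(\rho)=\rho^{n-1}\sqrt{1-\rho^2},\qquad
 f'(\rho)=\frac{\rho^{n-2}(n-1-n\rho^2)}{\sqrt{1-\rho^2}} .
\]
Points with $w=0$ are not critical for $u_0$, since $\nabla_wu_0\ne0$ there. So the critical set of $u_0$ consists of three circles:
\[
 C_0=\{z=0\},\qquad C_\pm=\{\rho=\rho_0,\ \cos\gamma=\pm1\},\qquad \rho_0^2=\frac{n-1}n .
\]
The circles $C_\pm$ are nondegenerate, and each is parametrized bijectively by $\alpha\in\R/2\pi\Z$.

\emph{Case 1: $n$ is odd.} We have $\rho_0^2/(1-\rho_0^2)=n-1$. By \eqref{crit-nonzero}, the restriction of $Y_1$ to $C_\pm$ is therefore a nonzero multiple of $\cos\alpha$. By Lemma~\ref{crit-bott}, for small $\delta$ the function $u_\delta$ has exactly four critical points outside a fixed small neighborhood of $C_0$, and they are nondegenerate.

In that neighborhood we use the coordinates $(z,\beta)$, in which
\[
 u_\delta=\sqrt{1-|z|^2}\,\re(z^{n-1}e^{i\beta})-\delta^{n-2}\bigl(\re z+O(|z|^3)\bigr).
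\]
For small $|z|$, the $z$-gradient of the first term has length at least $|z|^{n-2}$. Thus every critical point in the neighborhood satisfies $|z|=O(\delta)$. After the substitution $z=\delta\zeta$, the functions $\delta^{1-n}u_\delta$ converge in $C^2$ on compact sets to
\[
 G(\zeta,\beta)=\re(\zeta^{n-1}e^{i\beta}-\zeta).
\]
The equation $\nabla_\zeta G=0$ reads $(n-1)\zeta^{n-2}e^{i\beta}=1$. Its solutions form a single circle,
\[
 \zeta=re^{i\phi},\qquad\beta=-(n-2)\phi,\qquad r=(n-1)^{-1/(n-2)} .
\]
Along this circle the Hessian of $G$ in $\zeta$ is invertible, and $G=-\frac{n-2}{n-1}\,r\cos\phi$. So $G$ has exactly two critical points, both nondegenerate, and the same holds for $u_\delta$ near $C_0$. Together with Lemma~\ref{crit-gradient}, this shows that $u_\delta$ has type $(6,2)$.

\emph{Case 2: $n=2l$ is even.} With $\varepsilon=\delta^{n-1}$ we have
\[
 u_\delta=f(\rho)\cos\gamma+\varepsilon g(\rho),\qquad
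 g(\rho)=Q_0(\rho^2,1-\rho^2)=1-l(l+1)\rho^2+O(\rho^4).
\]
Points with $w=0$ are again not critical. The circle $C_0$ is critical, and it is nondegenerate because $g''(0)\ne0$ and $n-1\ge3$. For $0<\rho<1$, the critical points are given by
\[
 \cos\gamma=\pm1,\qquad\pm f'(\rho)+\varepsilon g'(\rho)=0 ,
\]
and each simple root $\rho$ gives one nondegenerate critical circle.

Near $\rho=0$ we have $-f'/g'=c\rho^{n-3}(1+O(\rho^2))$ with $c>0$. So this quotient has positive derivative on some interval $(0,\rho_1]$ with $\rho_1<\rho_0$. For small $\varepsilon$, this interval contains one simple root for the upper sign, which tends to $0$ with $\varepsilon$, and no root for the lower sign. On $[\rho_1,1)$ the function $g'$ is bounded, $f'$ has only the simple zero $\rho_0$, and $f'\to-\infty$ as $\rho\to1$. Hence this interval contains exactly one simple root for each sign, and both tend to $\rho_0$.

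Fix $\delta$ small. The critical set of $u_\delta$ then consists of $C_0$ and three further circles, all nondegenerate. On each of the three, $Y_2$ is a nonzero multiple of $\cos2\alpha$, by \eqref{crit-nonzero} and because $Q_2(0,1)=1$. On $C_0$ we have $Y_2=0$, while the harmonic $\widetilde Y_2(z,w)=Y_2(w,z)$ equals $\cos2\beta$. So for small $\kappa>0$, the harmonic $h=Y_2+\kappa\widetilde Y_2$ restricts to a Morse function with four critical points on each of the four circles. By Lemma~\ref{crit-bott}, $u_\delta+\eta h$ is Morse with $16$ critical points for small $\eta>0$. It has property $(G_1)$ by Lemma~\ref{crit-gradient} and openness.
\end{proof}

\subsection{Raising the dimension}

\begin{lemma}\label{crit-suspension}
Let $n\ge3$. If $\HH_n(\R^d)$ contains a harmonic of type $(N,M)$, then $\HH_n(\R^{d+1})$ contains one of type $(N+2M,M)$.
\end{lemma}
\begin{proof}
Let $u$ have type $(N,M)$, and let $y_1,\dots,y_M$ be the solutions of $\nabla u=a$ in property $(G_M)$. By Euler's identity, $\langle a,y_i\rangle=nu(y_i)\ne0$. For $(x,t)\in\R^d\times\R$ put
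\[
 Y(x,t)=\langle a,x\rangle\sum_{0\le2j\le n-1}(-1)^jc_j|x|^{2j}t^{n-1-2j},
\]
where $c_0=1$ and $2j(2j+d)c_j=(n+1-2j)(n-2j)c_{j-1}$. This recursion makes $Y$ harmonic. We show that $U_\delta=u(x)-\delta^{n-1}Y(x,t)$ has the required type for small $\delta>0$.

\emph{Critical points.} On $S^d$ we have $U_0=(1-t^2)^{n/2}u(x/|x|)$. Since $u$ is nonsingular, the critical points of $U_0$ are the two poles and the $N$ critical points of $u$ on the equator. The latter are nondegenerate, because $\partial_t^2U_0=-nu\ne0$ there. So $U_\delta$ has exactly $N$ critical points outside the polar caps $|x|<1/2$, all nondegenerate.

In the northern cap, with $x$ as coordinate,
\[
 U_\delta=u(x)-\delta^{n-1}\bigl(\langle a,x\rangle+O(|x|^3)\bigr).
\]
Since $|\nabla u(x)|\ge c|x|^{n-1}$, every critical point in the cap satisfies $|x|=O(\delta)$. After the substitution $x=\delta y$, the functions $\delta^{-n}U_\delta$ converge in $C^2$ on compact sets to $u(y)-\langle a,y\rangle$. The critical points of the limit are $y_1,\dots,y_M$, and they are nondegenerate. So the northern cap contains exactly $M$ critical points of $U_\delta$, all nondegenerate. By antipodal symmetry, the same holds for the southern cap.

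\emph{Property $(G_M)$.} The forms $U_\delta(x,s/\delta)$ converge to $V=u(x)-\langle a,x\rangle s^{n-1}$, so it suffices to treat $V$. If $(x,s)\ne0$ and $\nabla_xV=0$, then $s\ne0$ and $x=sy_i$ for some $i$. At such a point,
\[
 \partial_sV=-n(n-1)u(y_i)s^{n-1}\ne0 .
\]
Hence $V$ is nonsingular.

Consider the equation $\nabla V=(0,1)$. For even $n$, it has exactly one solution for each $i$. For odd $n$, the $y_i$ occur in pairs $\pm y$ with opposite values of $u$, and each pair gives exactly two solutions. In both cases there are $M$ solutions. In the coordinates $(y,s)$ with $x=sy$,
\[
 \nabla V=s^{n-1}\bigl(\nabla u(y)-a,\ -(n-1)\langle a,y\rangle\bigr).
\]
At a solution, the Jacobian matrix of this map is block triangular. Its diagonal blocks are $s^{n-1}\operatorname{Hess}u(y_i)$ and $-(n-1)^2s^{n-2}\langle a,y_i\rangle$, and both are invertible. Finally, $nV=s\ne0$ at each solution.
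\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit-high}]
Start from Proposition~\ref{crit-base} and apply Lemma~\ref{crit-suspension} $m-3$ times. We obtain $6+4(m-3)$ critical points for odd $n$, and $16+2(m-3)$ for even $n$.
\end{proof}

\section{Extensions, examples, and related results}\label{sec:extensions}

The proof of Proposition~\ref{crit-norm}(a) used the sphere only through orthogonality to polynomials of lower degree. It therefore also gives a two-variable counterpart of the fact that an orthogonal polynomial of degree $n$ on the line has $n$ real zeros.

\begin{theorem}\label{crit-orthogonal}
Let $\mu$ be a positive measure on $\R^2$ with finite moments, whose support lies in no algebraic curve. Let $P,Q$ be real polynomials of degree $n\ge2$ that are $\mu$-orthogonal to all polynomials of degree at most $n-2$. Suppose that $P$ and $Q$ have finitely many common zeros in $\R^2$, and that their leading forms have no common zero in $\R^2\setminus\{0\}$. Then
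\[
 \sum_p|d_p(P,Q)|\ge n,
\]
where the sum is over the real common zeros.
\end{theorem}
\begin{proof}
A nonconstant real common factor $g$ would have finitely many real zeros. It would thus have constant sign and degree at least two. Writing $P=gq$, we would get $\int gq^2\,d\mu=\int Pq\,d\mu=0$, which is impossible. So the homogenizations $F_1,F_2$ of $P,Q$ are coprime. They have no real common zero at infinity, and hence $\|\theta_F\|=2\sum_p|d_p(P,Q)|$.

If the sum were less than $n$, Proposition~\ref{crit-halfplane}(a) would give polynomials $h_1,h_2$ of degree at most $n-2$ such that $h_1P+h_2Q$ is a nonzero sum of squares. Its $\mu$-integral would be both positive and zero.
\end{proof}

For Gaussian $\mu$, Theorem~\ref{crit-orthogonal} bounds from below the number of vortices of a generic complex eigenfunction at the $n$th excited level of the isotropic planar harmonic oscillator.

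\begin{remark}
Harmonic forms correspond to traceless symmetric tensors, and antipodal pairs of critical points correspond to real eigenvectors up to scale; see \cite{Kozhasov}. In this language, Theorem~\ref{crit-main}(c) says that a generic traceless symmetric tensor of order $n$ on $\R^3$ has at least $2n-1$ real eigenvectors among its $n^2-n+1$ complex ones, and that this is best possible. For $n=3$ this agrees with the analysis of octupolar tensors by Gaeta and Virga \cite{GV2016}.
\end{remark}

\begin{remark}
A count of dimensions shows why the lower bound stops at $S^2$. Lemma~\ref{crit-inertia} compares twice the dimension of the space of forms of degree $n-1$ with the number of complex critical lines. On $S^m$ these grow like $2n^m/m!$ and $n^m$. For $m=2$ the leading terms cancel and the difference is $2n-1$. For $m\ge3$ the difference is negative when $n$ is large.

We have not determined the exact minimum for $m\ge3$. For even $n$, a harmonic descends to $\R\PP^m$, so Lusternik--Schnirelmann theory gives at least $2m+2$ critical points. For even $n\ge6$ the minimum therefore lies between $2m+2$ and $2m+10$.
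\end{remark}

We close with the sources of the ingredients. For $n=2$ and a map without real zeros, Proposition~\ref{crit-halfplane}(a) is a weak form of the Finsler--Calabi theorem on pencils of quadratic forms \cite{Calabi1964}. That theorem also follows from Brickman's convexity theorem \cite{Brickman1961}, whose three-variable case is contained in the main result of \cite{LuanTam}. Proposition~\ref{crit-halfplane} may thus be read as a higher-degree form of the half-plane argument in \cite[Lemma~2.2]{LuanTam}.

Counting real solutions by the signature of a quadratic form goes back to Hermite. Arnold \cite{Arnold1978} and Khovanskii \cite{Khovanskii1979} used subspaces of polynomials of low degree to bound such signatures from above, whereas we use a positive subspace to bound them from below. Functionals that are positive on squares and supported on the intersection of two curves appear in the cubature formulas of Stroud \cite{Stroud1969} and Mysovskikh \cite{Mysovskikh1981}. They also appear in Blekherman's study of sums of squares \cite{Blekherman2012}, where inertia restricts the number of nonreal points. The argument that excludes a factor of constant sign in Proposition~\ref{crit-norm} is due to Brelot and Choquet \cite{BC1955}.

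The harmonics in Example~\ref{crit-examples} are classical, and their critical points are tabulated in \cite{Couey}. Perturbing a harmonic with circles of critical points, and then inducting on the dimension, is the method by which Gichev \cite{Gichev2009} and Kozhasov \cite{Kozhasov} reached the maximal count. Section~\ref{sec:high} uses a different starting point and a different inductive step to keep the count small.

\section*{AI disclosure}
This manuscript was written by an AI language model. Its proofs have not been refereed or verified by computer.

\end{document}
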